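\documentclass{asl}
\usepackage[english]{babel}
\usepackage{hyperref}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\Ex}{\mathbb E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Part I of Martin's conjecture for Borel functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved in ZFC that every Borel function which preserves Turing equivalence is, on a cone, either constant in degree or above the identity. This is part I of Martin's conjecture for Borel functions. Applications to initial segments of the Turing degrees and to Borel equivalence relations are given.
\end{abstract}

\maketitle

\section{Introduction}

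The subject of this paper is the definable maps from the Turing degrees $\mc D$ to themselves. Such maps are most easily handled through functions on reals, that is, on elements of $2^\omega$.

\begin{df}
A \emph{cone} is a set of the form $\{x \mid x\geq_T b\}$. A set of reals is \emph{cofinal} if it meets every cone. A function $f:2^\omega\to2^\omega$ is \emph{invariant} if $x\equiv_T y$ implies $f(x)\equiv_T f(y)$. It is
\begin{enumerate}
\item \emph{constant on a cone} if it maps some cone into a single degree, and
\item \emph{increasing on a cone} if $x\leq_T f(x)$ for all $x$ in some cone.
\end{enumerate}
A \emph{pointed family over $t$} is a family of reals $(x_g)_{g\in2^\omega}$ such that $x_g$ and $t\oplus g$ are computed from each other by two Turing functionals that do not depend on $g$.
\end{df}

Determinacy enters only through the following facts.

\begin{pro}[Martin]\label{pro:martin}
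\begin{enumerate}
\item A cofinal Borel set which is closed under $\equiv_T$ contains a cone.
\item If a union of countably many Borel sets is cofinal, then one of these sets contains a pointed family.
\end{enumerate}
\end{pro}

\begin{proof}
For (1) see \cite{Ma68,Ma75}. In (2), one of the sets is cofinal. By Borel determinacy it contains the paths of a perfect tree $T$ all of whose paths compute $T$; see \cite[Lemma 3.5]{MSS}. By the Baire category theorem, a single functional computes $T$ from a set of paths that is dense above some node. Above that node, $T$ can be thinned out, recursively in $T$, to a perfect tree on whose paths the functional always computes $T$. Let $t=T$, and let $x_g$ be the path of the thinner tree that branches according to $g$.
\end{proof}

Slaman and Woodin proved that every automorphism of $\mc D$ is induced by a Borel invariant function and fixes the cone above $\mb 0''$; see \cite{Sl}. Kjos-Hanssen \cite{KH} gave proofs of the second statement based on local initial segments, and asked whether the base could be lowered to $\mb 0'$. A proof that $\mc D$ is rigid has recently been announced \cite{OAI}.

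The corresponding problem for arbitrary definable invariant functions, which need not respect the order, is Martin's conjecture. Its part I asserts that each such function is constant or increasing on a cone. Its part II asserts that the increasing ones are prewellordered, with the jump as successor. Steel \cite{St} and Slaman and Steel \cite{SS} proved the conjecture for uniformly invariant functions. Part I was proved in \cite{SS} for functions with $f(x)\leq_T x$, and by Lutz and Siskind \cite{LS} for order-preserving and for measure-preserving functions. Steifer \cite{Ste} has shown that countable-to-one Borel invariant functions have cofinal range, and a Lebesgue measure version of the conjecture is the subject of \cite{LM}.

Lebesgue measure on $2^\omega$ is denoted by $\lambda$ and expectation by $\Ex$. ``Almost every'' always refers to $\lambda$.

\section{Results and applications}

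\begin{thm}\label{thm:main}
Every Borel invariant function is constant on a cone or increasing on a cone.
\end{thm}

The proof is divided according to how the function reacts when a random real is joined to its argument.

\begin{df}
An invariant function $f$ is \emph{stable} if, for every $t$ in some cone, $f(t\oplus g)\equiv_T f(t)$ for almost every $g$.
\end{df}

\begin{pro}\label{pro:dich}
Every Borel invariant function is stable or increasing on a cone.
\end{pro}

\begin{thm}\label{thm:stable}
Every stable Borel invariant function is constant on a cone.
\end{thm}

Theorem \ref{thm:main} follows at once. Proposition \ref{pro:dich} belongs to the circle of ideas of \cite{Ste,LM}. It is proved below by adapting Steifer's argument, and no priority is claimed for it. The main contribution is Theorem \ref{thm:stable}.

A first application is that lattice initial segments cannot be constructed in a Borel and degree invariant way, except trivially.

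\begin{cor}
Let $f$ be Borel and invariant, and suppose that $[\mb 0,\deg f(x)]$ is a lattice for all $x$ in some cone. (For example, $f(x)$ might always have minimal degree.) Then $f$ is constant on a cone.
\end{cor}

\begin{proof}
There are two degrees with no meet \cite{KP}. If $f(x)$ bounds both, then $[\mb 0,\deg f(x)]$ is not a lattice. So $f$ is not increasing on a cone.
\end{proof}

The next application says that Martin's cone measure is strongly ergodic. Here $E_0$ is the relation of eventual equality on $2^\omega$.

\begin{cor}
If $h:2^\omega\to2^\omega$ is Borel and $x\equiv_T y$ implies $h(x)\mathrel{E_0}h(y)$, then $h$ maps some cone into a single $E_0$-class.
\end{cor}

\begin{proof}
Choose strings $\sigma_n^0\neq\sigma_n^1$ with $|\sigma_n^0|=|\sigma_n^1|$ such that every concatenation $\varphi(u)=\sigma_0^{u(0)}\sigma_1^{u(1)}\cdots$ is 1-generic. Then $\varphi\circ h$ is invariant and none of its values computes $\mb 0'$. Hence it is constant on a cone. Since $\varphi$ is injective, $h$ takes countably many values on that cone. So the preimage of some $E_0$-class is cofinal, and Proposition \ref{pro:martin}(1) applies.
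\end{proof}

More generally, Theorem \ref{thm:main} is the form of Martin's conjecture assumed by Thomas \cite{Th}. The consequences drawn there for countable Borel equivalence relations are therefore theorems of ZFC.

\begin{rem}
Part II of the conjecture is not proved here. Neither is part I for non-Borel functions under the axiom of determinacy, since Section \ref{sec:stable} uses the transfinite jump hierarchy.
\end{rem}

\section{An overview of the proofs}

Suppose $f$ is stable but not constant on a cone, and let $\alpha$ be least such that $f(x)\leq_T x^{(\alpha)}$ on a cone. A splitting tree excludes $\alpha=0$. Three steps then lead to a contradiction.
\begin{enumerate}
\item Some $z\equiv_T f(x)$ has initial segments of high Kolmogorov complexity relative to the earlier jumps of $x$, at lengths taken from a list that does not depend on $x$.
\item Parities of these segments, selected by a parameter $r$, form a sequence on which no gambler can win much, even if the gambler is gradually shown $x^{(\alpha)}$. This is proved for $x=t\oplus r$ with $r$ random, where stability makes $z$ independent of $r$. It is then transferred to a fixed $r$ and a cone of degrees.
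\item On a pointed family $(x_g)$ the bound on the winnings becomes uniform. By stability the sequence takes only countably many values for almost all $g$. A gambler who bets according to $g$ shows that these two facts are incompatible.
\end{enumerate}

The first two steps both pass from a random parameter to a fixed one. This is done by the following lemma.

\begin{lem}\label{lem:transfer}
Let $P(x,r)$ be a Borel relation that depends only on $r$ and the degree of $x$. Let $P^*$ be the set of $r$ such that $P(x,r)$ holds on a cone of $x$.
\begin{enumerate}
\item $P^*$ has the Baire property.
\item Suppose that for cofinally many $t$, $P(t\oplus r,r)$ holds for almost every $r$. Then almost every $r$ is in $P^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that $b$ \emph{decides} $r$ if $P(x,r)$ has the same truth value for all $x\geq_T b$. This is a coanalytic condition. Let $M$ be a countable transitive model of a large finite fragment of ZFC containing a Borel code for $P$. Suppose $r$ is Cohen generic or random over $M$. By Proposition \ref{pro:martin}(1) in $M[r]$ and $\Pi^1_1$ absoluteness, some real in $M[r]$ decides $r$. The value of a name for a real is a Borel function of $r$, and $M$ contains only countably many names. Joining these values gives Borel functions $B_1,B_2$ such that $B_1(r)$ decides $r$ for comeager many $r$, and $B_2(r)$ decides $r$ for almost every $r$.

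On a comeager set, $r\in P^*$ is equivalent to $P(B_1(r),r)$. This proves (1).

By Lusin's theorem $B_2$ is continuous on each of countably many closed sets whose union is conull. If $t$ computes codes for these restrictions, then $B_2(r)\leq_T t\oplus r$ for almost every $r$. Choose such a $t$ which also satisfies the hypothesis of (2). Then for almost every $r$, the real $t\oplus r$ decides $r$ and $P(t\oplus r,r)$ holds.
\end{proof}

\section{Decoding by majority}

In this section $f$ is Borel and invariant. The majority procedure below, and in essence part (2) of the next lemma, are due to Steifer \cite[Lemma 3.1]{Ste}. For part (1) the procedure is allowed to consult $g$, and its final step is a statistical test.

\begin{lem}\label{lem:decode}
Let $t$ be such that no single degree contains $f(t\oplus g)$ for almost every $g$.
\begin{enumerate}
\item $t\leq_T f(t\oplus g)\oplus g$ for almost every $g$.
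\item If $g\mapsto f(t\oplus g)$ is countable-to-one on a conull Borel set, then $t\leq_T f(t\oplus g)$ for almost every $g$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) put $F(g)=f(t\oplus g)$. In case (2) use the Lusin--Novikov theorem to divide the conull set into countably many Borel pieces on which the map is injective, and prefix $0^n1$ to its values on the $n$th piece. This gives a Borel $F$, injective on a conull set, with $F(g)\equiv_T f(t\oplus g)$.

Let $\mathbb F$ be the free group on $32$ generators. Identify $2^\omega$ recursively with $2^{\mathbb Z\times\mathbb F}$, and call $\{i\}\times\mathbb F$ row $i$. The group $\mathbb F$ acts by translation within each row. This action is ergodic and commutes with the shift $\gamma$ that moves row $i+1$ to row $i$. Let $\Delta$ consist of the $64$ maps $\gamma\delta$, where $\delta$ is a generator or the inverse of one. They preserve $\lambda$ and the degree of $F(g)$.

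For a Borel set $E$, let $M(E)$ be the set of $g$ such that $sg\in E$ for at least half of the $s\in\Delta$. Since $\mathbb F$ permutes the nonconstant Walsh functions freely, its representation on the functions of mean zero in $L^2(\lambda)$ is a multiple of the regular representation. By Kesten \cite{Ke}, the average of the $64$ maps $\delta$ has norm $\sqrt{63}/32<1/4$ there. Chebyshev's inequality gives
\begin{equation}\label{eq:expand}
\lambda(E)\leq\tfrac1{10}\quad\Longrightarrow\quad
\lambda(M(E))\leq\frac{\lambda(E)}{16\,(2/5)^2}\leq\frac{\lambda(E)}2 .
\end{equation}

\emph{The table.} Let $e(g)$ be the least index of a functional computing $\bigoplus_{s\in\Delta}F(sg)$ from $F(g)$. This is a Borel function of $g$. In case (1) it therefore agrees, outside a set $B$ with $\lambda(B)<1/100$, with a finite table that reads finitely many bits of $g$. Choose $a\geq1$ so that these bits lie in rows $[-a,a]$. In case (2), $e(g)$ is almost everywhere a Borel function of $F(g)$. So there is such a table that reads finitely many bits of $F(g)$ instead; put $a=1$.

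\emph{The test.} Let $g^*$ be obtained from $g$ by resampling all rows above $a$. The event $F(g)\equiv_T F(g^*)$ is invariant under the diagonal action of $\mathbb F$, which is Bernoulli, so it has probability $0$ or $1$. Suppose the probability is $1$. The reflection $i\mapsto 2a+1-i$ of the rows preserves the degree of $F$, so resampling the rows $i\leq a$ also preserves this degree almost surely. Doing both shows that the degree is almost everywhere constant, contrary to hypothesis.

Hence there is $L$ such that $F(g)\res L=F(g^*)\res L$ with probability less than $1/100$. Choose $c>a$ such that $F(g)\res L$ agrees, outside a set of measure $1/200$, with a function of rows $[-c,c]$ of $g$. This function takes the same value on $g$ and $g^*$ with probability less than $2/100$.

Put $p=3c$. Let $\tau$ exchange the blocks of rows $(kp+a,kp+c]$ and $(kp+c,kp+2c-a]$ for each $k$ with $t(k)=1$. Then $\tau$ is recursive in $t$, preserves $\lambda$, and commutes with $\mathbb F$. In particular $F(\tau g)\equiv_T F(g)$. Write $\tau_i=\gamma^i\tau\gamma^{-i}$.

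If $t(k)=0$, then $\tau_{kp}h$ agrees with $h$ on rows $[-c,c]$. If $t(k)=1$, then on those rows the pair $(h,\tau_{kp}h)$ is distributed like $(g,g^*)$. So outside a set $W_{kp}$ of measure at most $3/100$,
\[
t(k)=0\iff F(h)\res L=F(\tau_{kp}h)\res L .
\]
Let $W_i=\emptyset$ when $p$ does not divide $i$.

\emph{The procedure.} To compute $t(k)$, consider the tree of words $w$ over $\Delta$ of length at most $kp$, the children of $w$ being the words $sw$. Each node carries two possibly partial sequences, its candidates for $F(wg)$ and $F(w\tau g)$. The root carries the true values, and the candidates of the children are computed from those of the parent using the indices given by the table. A leaf waits for the first $L$ bits of both candidates, and votes $0$ if they agree and $1$ otherwise. Any other node casts a vote as soon as more than half of its children have cast that vote. The output is the vote of the root.

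In case (2) this is recursive in $F(g)\oplus F(\tau g)$, uniformly in $k$. In case (1) the table also reads bits of $g$ and $\tau g$, but only in rows below $kp+a$. These bits can be computed from $g$ and $t\res k$. So in either case, if the output is $t(k)$ for all $k$, the required reduction exists.

If $w$ has length $i$, then $w\tau g=\tau_i wg$. For $i\leq n$, let $E_{i,n}$ be the set of $h$ such that a node of depth $i$, with $wg=h$ and correct candidates, fails to vote $t(k)$ in the computation for some $k$ with $i\leq kp<n$. Then $E_{n,n}=\emptyset$, and for $i<n$,
\[
E_{i,n}\subseteq B\cup\tau_i^{-1}B\cup W_i\cup M(E_{i+1,n}).
\]
By \eqref{eq:expand} and downward induction, $\lambda(E_{i,n})\leq 1/10$. The sets $E_{0,n}$ increase with $n$, so the required reduction exists on a set of measure at least $9/10$. Its existence is an $\mathbb F$-invariant property of $g$, and hence holds almost everywhere.
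\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:dich}]
The set of $t$ satisfying the hypothesis of Lemma \ref{lem:decode} is Borel and closed under $\equiv_T$. So it or its complement contains a cone.

In the first case let $t$ be in that cone. For every $g_0$, Lemma \ref{lem:decode}(1) applied to $t\oplus g_0$ gives
\[
g_0\leq_T f(t\oplus g_0\oplus g_1)\oplus g_1
\]
for almost every $g_1$. By Fubini's theorem, fix $g_1$ for which this holds for almost every $g_0$, and put $t_1=t\oplus g_1$. Then $g_0\mapsto f(t_1\oplus g_0)$ is countable-to-one on a conull Borel set. By Lemma \ref{lem:decode}(2), for almost every $g_0$ the real $f(t_1\oplus g_0)$ computes $t_1$, and therefore also $g_0$. Thus $\{x\mid x\leq_T f(x)\}$ is cofinal, and so contains a cone.

In the second case let $t$ be in the cone, and let $\mb d$ be the degree of $f(t\oplus g)$ for almost every $g$. By Fubini's theorem there is $g_0$ such that $f(t\oplus g_0)\in\mb d$ and $f(t\oplus g_0\oplus g_1)\in\mb d$ for almost every $g_1$. So the set of $x$ with $f(x\oplus g)\equiv_T f(x)$ for almost every $g$ is cofinal. It contains a cone, and $f$ is stable.
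\end{proof}

\section{Stable functions}\label{sec:stable}

Fix a stable Borel invariant function $f$. Since $f$ is Borel, there is a least countable ordinal $\alpha$ such that $f(x)\leq_T x^{(\alpha)}$ on a cone. By Proposition \ref{pro:martin}(1), choose $b$ computing a presentation of $\alpha$ such that every $x\geq_T b$ satisfies the stability condition, and
\begin{equation}\label{eq:alpha}
f(x)\leq_T x^{(\alpha)},\qquad f(x)\not\leq_T x^{(\beta)}\quad\text{for all }\beta<\alpha .
\end{equation}
From now on $t$ and $x$ range over the cone above $b$, and all computations have access to $b$.

The case $\alpha=0$ is covered by \cite{SS}. With stability it reduces to Spector's splitting trees \cite{Sp}.

\begin{lem}\label{lem:zero}
If $\alpha=0$ then $f$ is constant on a cone.
\end{lem}

\begin{proof}
By Proposition \ref{pro:martin}(2) there are a pointed family over some $t$ and a functional $\Phi$ with $f(x_g)=\Phi(t\oplus g)$ for all $g$. If this value is the same for all $g$ extending some string, then $f$ is constant on the cone above $t$. Otherwise $t$ computes a perfect $\Phi$-splitting tree. Let $\hat g$ be its path that branches according to $g$. The reals $f(x_{\hat g})$ are pairwise distinct. But $x_{\hat g}\equiv_T t\oplus g$, so for almost every $g$ they lie in the countable set $\deg f(t)$. This is impossible.
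\end{proof}

Assume for the rest of the section that $\alpha>0$. A contradiction will be derived.

Fix a recursive sequence $\beta_0\leq\beta_1\leq\cdots$ of ordinals below $\alpha$ with $\sup_j(\beta_j+1)=\alpha$. Using a pairing function with $j\leq\langle j,e\rangle$, put
\[
J(x)=\{\langle j,e\rangle\mid e\in (x^{(\beta_j)})'\},
\]
so that $J(x)\equiv_T x^{(\alpha)}$. Let $K_j^x$ be prefix-free Kolmogorov complexity relative to $x^{(\beta_j)}$. It is recursive in $J(x)$, uniformly in $j$. Two standard facts are needed.
\begin{enumerate}
\item[(J1)] If $y\leq_T x$, then $y^{(\beta_j)}\leq_T x^{(\beta_j)}$ uniformly in $j$, and $y\oplus J(y)\leq_m J(x)$. These reductions depend only on the index of the given one.
\item[(J2)] The measure of the set of $g$ satisfying a given $\Sigma^0_1$ condition on $(t\oplus g)^{(\beta_j)}$ is left-r.e.\ in $t^{(\beta_j)}$, uniformly. Hence $J(t)$ uniformly computes the measures of Boolean combinations of such sets.
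\end{enumerate}
Both are proved by effective transfinite induction. For (J2), suppose $t^{(\beta)}$ computes $\lambda\{g\mid\sigma\subset(t\oplus g)^{(\beta)}\}$ uniformly in $\sigma$. Then $\Sigma^0_1$ conditions have measures left-r.e.\ in $t^{(\beta)}$, and inclusion--exclusion gives the same hypothesis for $\beta+1$. Limit stages follow by uniformity.

\begin{lem}\label{lem:K}
Let $(x_g)$ be a pointed family over $t$ and let $(\sigma_n)$ be any sequence of strings. For almost every $g$, for all sufficiently large $n$ and all $j<n$,
\[
|K_j^{x_g}(\sigma_n)-K_j^t(\sigma_n)|<n .
\]
\end{lem}

\begin{proof}
By (J1), $K_j^{x_g}\leq K_j^t+O(\log(j+2))$. By (J1) and (J2), the function $\sigma\mapsto\int 2^{-K_j^{x_g}(\sigma)}\,dg$ is left-r.e.\ in $t^{(\beta_j)}$ uniformly in $j$, and its sum is at most $1$. By the coding theorem it is at most $c(j+1)^22^{-K_j^t(\sigma)}$ for some constant $c$. So $K_j^{x_g}(\sigma_n)\leq K_j^t(\sigma_n)-n$ has probability at most $c(j+1)^22^{-n}$. Sum over $j<n$ and apply the Borel--Cantelli lemma.
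\end{proof}

\subsection*{Segments of high complexity}

\begin{lem}\label{lem:rich}
There is an increasing $\ell:\omega\to\omega$ such that for every $t$ in some cone there is $z\equiv_T f(t)$ satisfying
\begin{equation}\label{eq:rich}
\text{for each $j$,}\quad K_j^t(z\res\ell(n))>2n^4\quad\text{for infinitely many $n$.}
\end{equation}
\end{lem}

\begin{proof}
Say that $x$ \emph{predicts $z$ on} $A\subseteq\omega$ if there are $j$ and a partial $x^{(\beta_j)}$-recursive function $\psi$ such that $\psi(z\res i)=z(i)$ for all $i\in A$. Let $P(x,A)$ say that $x\geq_T b$ and that $x$ predicts every $z\equiv_T f(x)$ on $A$. This relation is Borel and depends only on $A$ and the degree of $x$.

The set $P^*$ of Lemma \ref{lem:transfer} contains the finite sets and is closed under subsets. It is closed under unions of two sets $A,A'$, because any $x\geq_T A$ can combine the two predictors. It does not contain $\omega$: a predictor on $\omega$ computes $z$, contrary to \eqref{eq:alpha}. So $P^*$ is a proper ideal with the Baire property. Such an ideal is meager, and by Talagrand \cite{Ta} there is a partition of $\omega$ into finite intervals $I_1<I_2<\cdots$ such that no member of $P^*$ contains infinitely many of them. Put
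\[
k(n)=2^{(n+1)^5},\qquad \ell(n)=\min I_{k(n)} .
\]
Let $A(r)$ be the union of those $I_k$ for which the $k$th column of $r$, read as a number in $[0,1]$, is less than $1/k$. For almost every $r$ the set $A(r)$ contains infinitely many intervals, and so $A(r)\notin P^*$.

Suppose the lemma fails for this $\ell$. Then there are cofinally many $t\geq_T\ell$ for which no $z\equiv_T f(t)$ satisfies \eqref{eq:rich}. Fix such a $t$ and any $z\equiv_T f(t)$. For some $j$ and all large $n$, the string $z\res\ell(n+1)$ belongs to
\[
V_n=\{\sigma\in2^{\ell(n+1)}\mid K_j^t(\sigma)\leq 2(n+1)^4\}.
\]
These sets are uniformly r.e.\ in $t^{(\beta_j)}$, and $|V_n|\leq 2^{2(n+1)^4}$. For a string $\rho$ with $\ell(n)\leq|\rho|<\ell(n+1)$, let $\psi(\rho)=\sigma(|\rho|)$, where $\sigma$ is the first extension of $\rho$ enumerated into $V_n$.

For large $n$ and $\ell(n)\leq i<\ell(n+1)$, the value $\psi(z\res i)$ is defined. Each wrong prediction in this range eliminates a member of $V_n$, so there are at most $|V_n|$ of them. The position of each lies in $A(r)$ with probability at most $1/k(n)$. Since $\sum_n|V_n|/k(n)<\infty$, for almost every $r$ the function $\psi$ fails only finitely often on $A(r)$, and these failures can be patched.

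There are only countably many $z\equiv_T f(t)$, and by stability they are the reals equivalent to $f(t\oplus r)$ for almost every $r$. Hence $P(t\oplus r,A(r))$ holds for almost every $r$. Lemma \ref{lem:transfer}(2), applied to the relation $P(x,A(r))$, now gives $A(r)\in P^*$ for almost every $r$. This is a contradiction.
\end{proof}

\subsection*{A sequence that resists gamblers}

Fix $\ell$ as in Lemma \ref{lem:rich}. The columns of a parameter $r$ are now read as a number $u\in[0,1]$ and reals $s_0,s_1,\ldots$. Put
\[
\theta_n=(1+u)n^4,\qquad \chi(\sigma,s)=(-1)^{\sum_{i<|\sigma|}\sigma(i)s(i)} .
\]
For $v\in\omega$, let $n_v(x,z)$ be the least $n>v$ with $K_v^x(z\res\ell(n))>\theta_n$, if there is one, and let
\[
\zeta_v(x,z)=\chi\bigl(z\res\ell(n_v(x,z)),\,s_v\bigr)\in\{-1,1\}.
\]
A \emph{strategy} is a partial recursive function from binary strings to rationals in $[-1/2,1/2]$, taken to be $0$ where it is undefined. List the strategies as $S_0,S_1,\ldots$.

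\begin{df}\label{df:good}
A pair $(x,z)$ is \emph{$r$-good} if the following conditions hold.
\begin{enumerate}
\item $z\equiv_T f(x)$, every $n_v(x,z)$ is defined, and the sequence $\zeta(x,z)$ is recursive in $J(x)$.
\item For all sufficiently large $n$ and all $v<n$, $|K_v^x(z\res\ell(n))-\theta_n|>n$.
\item There is $C\in\omega$ such that for all $e$ and $w$,
\[
\prod_{v<w}\bigl(1+S_e(J(x)\res v)\,\zeta_v(x,z)\bigr)\leq 2^{e+C}.
\]
\end{enumerate}
\end{df}

The next lemma shows that a random parity of a complex string is almost independent of a short piece of the jump. The counting of large Fourier coefficients is familiar from the Goldreich--Levin theorem \cite{GL}.

\begin{lem}\label{lem:fourier}
Fix $t\geq_T\ell$ and let $r$ be distributed according to $\lambda$. Let $\mc G_v$ be the $\sigma$-algebra generated by $J(t\oplus r)\res v$ and the columns of $r$ other than $s_v$. For all sufficiently large $n$, all $v<n$, and all $\sigma\in2^{\ell(n)}$ with $K_v^t(\sigma)>n^4$,
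\[
\Ex\,\bigl|\Ex[\chi(\sigma,s_v)\mid\mc G_v]\bigr|\leq3\cdot2^{-n}.
\]
\end{lem}

\begin{proof}
For $i<v$ let $E_i=\{r\mid i\in J(t\oplus r)\}$. Put $\varepsilon=2^{-2n-1}$, and choose a multiple $q_i$ of $\varepsilon/2$ with $q_i<\lambda(E_i)<q_i+\varepsilon$. Given $q_i$, by (J2) the oracle $t^{(\beta_v)}$ can find a clopen set $C_i$ with $\lambda(C_i\cap E_i)>q_i$ and $\lambda(C_i)<q_i+\varepsilon$. Then $\lambda(C_i\mathbin{\triangle}E_i)\leq2^{-2n}$. The numbers $n,v$ and all the sets $C_i$ are described by $O(n^2)$ bits relative to $t^{(\beta_v)}$.

Let $D$ range over the at most $2^v$ atoms of the algebra generated by the $C_i$, and write $r^-$ for the columns other than $s_v$. For $\rho\in2^{\ell(n)}$ put
\[
\widehat D(\rho,r^-)=\int 1_D(r)\,\chi(\rho,s_v)\,ds_v,\qquad
W(\rho)=\sum_D\Ex\bigl[\widehat D(\rho,r^-)^2\bigr].
\]
The functions $\chi(\rho,\cdot)$ are orthonormal, so Bessel's inequality gives $\sum_\rho W(\rho)\leq\sum_D\lambda(D)=1$. Thus at most $2^{3n}$ strings $\rho$ have $W(\rho)\geq2^{-3n}$. They can be listed from $n$, $v$, $\ell(n)$ and the $C_i$, so each has $K_v^t(\rho)=O(n^2)$. For large $n$ it follows that $W(\sigma)<2^{-3n}$.

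Let $G$ be $\mc G_v$-measurable with $|G|\leq1$. It is a function of $r^-$ and the indicators of the $E_i$. Replacing each $E_i$ by $C_i$ gives a function $\sum_D G_D(r^-)1_D$, with $|G_D|\leq 1$, that differs from $G$ on a set of measure at most $v2^{-2n}$. By the Cauchy--Schwarz inequality,
\begin{align*}
\Ex[G\,\chi(\sigma,s_v)]&\leq 2v2^{-2n}+\sum_D\Ex|\widehat D(\sigma,r^-)|\\
&\leq 2v2^{-2n}+(2^vW(\sigma))^{1/2}\leq3\cdot2^{-n}.
\end{align*}
Take $G$ to be the sign of the conditional expectation.
\end{proof}

\begin{lem}\label{lem:good}
There is $r$ such that, for cofinally many $x$, some pair $(x,z)$ is $r$-good.
\end{lem}

\begin{proof}
Let $t\geq_T\ell$ be in the cone of Lemma \ref{lem:rich}, and let $z\equiv_T f(t)$ satisfy \eqref{eq:rich}. It will be shown that, with $x=t\oplus r$, the pair $(x,z)$ is $r$-good for almost every $r$. This suffices, by Lemma \ref{lem:transfer}(2) applied to the relation ``there is an $r$-good pair $(x^*,z)$ with $x^*\equiv_T x$''. That relation is Borel, since its quantifiers can be replaced by quantifiers over indices.

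\emph{Conditions (1) and (2).} By stability, $z\equiv_T f(x)$ almost surely. Since $\theta_n\leq 2n^4$, for each $v$ there are infinitely many $n$ with $K_v^t(z\res\ell(n))>\theta_n$. The event $|K_v^t(z\res\ell(n))-\theta_n|\leq2n$ has probability at most $4/n^3$, which is summable over the pairs $v<n$. Combine the Borel--Cantelli lemma with Lemma \ref{lem:K}. Almost surely, for all large $n$ and all $v<n$, the number $K_v^x(z\res\ell(n))$ is at distance more than $n$ from $\theta_n$, and on the same side as $K_v^t(z\res\ell(n))$.

This proves (2). It also shows that every $n_v(x,z)$ is defined, and that
\begin{equation}\label{eq:agree}
\zeta_v(x,z)=\zeta_v(t,z)\quad\text{for all sufficiently large }v .
\end{equation}
The oracle $J(x)$ computes $z$, $r$, $\ell$ and the functions $K_v^x$, and $u$ is almost surely irrational. So $\zeta(x,z)\leq_T J(x)$, which completes (1).

\emph{Condition (3).} Write $\zeta_v$ for the random variable $\zeta_v(t,z)$. It depends only on $u$ and $s_v$. Let $\mc F_v\subseteq\mc G_v$ be generated by $J(t\oplus r)\res v$ and $\zeta_0,\ldots,\zeta_{v-1}$, and put $\mu_v=\Ex[\zeta_v\mid\mc F_v]$. The event $n_v(t,z)=n$ depends only on $u$, and it is empty unless $K_v^t(z\res\ell(n))>n^4$. So for large $v$, Lemma \ref{lem:fourier} gives
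\[
\Ex|\mu_v|\leq\Ex\,\bigl|\Ex[\zeta_v\mid\mc G_v]\bigr|\leq\sum_{n>v}3\cdot2^{-n}=3\cdot2^{-v}.
\]
Hence $\prod_v(1+|\mu_v|)$ is almost surely finite.

Let $a_{e,v}=S_e(J(t\oplus r)\res v)$, which is $\mc F_v$-measurable. The sequence
\[
M_w=\sum_e2^{-e}\prod_{v<w}\frac{1+a_{e,v}\zeta_v}{1+a_{e,v}\mu_v}
\]
is a nonnegative martingale for $(\mc F_w)$, so it is almost surely bounded. Therefore $2^{-e}\prod_{v<w}(1+a_{e,v}\zeta_v)$ is almost surely bounded, uniformly in $e$ and $w$. By \eqref{eq:agree}, passing to $\zeta_v(x,z)$ affects only a finite set of $v$, independent of $e$, and multiplies each affected factor by at most $3$. This proves (3).
\end{proof}

\subsection*{The gambler}

\begin{lem}\label{lem:gambler}
Let $(x_g)$ be a pointed family over $t$, and let $\Psi$ be a functional such that $\zeta^g=\Psi(J(x_g))\in\{-1,1\}^\omega$ for all $g$. Suppose there is $C$ such that
\begin{equation}\label{eq:bound}
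\prod_{v<w}\bigl(1+S_e(J(x_g)\res v)\,\zeta^g_v\bigr)\leq2^{e+C}
\qquad\text{for all }g,e,w .
\end{equation}
Then no countable set contains $\zeta^g$ for almost every $g$.
\end{lem}

\begin{proof}
By (J1) there is a recursive $\pi$ with $(J(t)\oplus g)(i)=J(x_g)(\pi(i))$ for all $i$ and $g$. By (J1) and (J2), the two numbers $\lambda\{g\supset\sigma\mid\zeta^g_v=\pm1\}$ are left-r.e.\ in $J(t)$. Their sum is $2^{-|\sigma|}$, so $J(t)$ computes them, uniformly in $\sigma$ and $v$.

Consider the following procedure with oracle $J(t)\oplus g$. Start with $m_0=0$ and $k_0=1$. At the beginning of round $j$, the part of $g$ that has been read is $\sigma=g\res m_j$.
\begin{enumerate}
\item[(a)] Let $v_j$ be the least number that exceeds all earlier $v_i$, and exceeds $\pi(i)$ whenever $i$ is an oracle position consulted so far or is the position of $g(m_j)$.
\item[(b)] Read $g(m_j)$ and set the stake $a_j=(-1)^{g(m_j)}2^{-k_j}$.
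\item[(c)] Using only $J(t)$, $\sigma$ and $v_j$, find $m_{j+1}>m_j$ and a $\{-1,1\}$-valued function $p$ on the extensions of $\sigma$ of length $m_{j+1}$ such that
\[
\lambda\{h\supset\sigma\mid\zeta^h_{v_j}\neq p(h\res m_{j+1})\}<8^{-j}2^{-|\sigma|}.
\]
Let $\xi_j$ be the more frequent value of $p$, with $\xi_j=1$ in case of a tie.
\item[(d)] Read $g\res m_{j+1}$ and put $p_j=p(g\res m_{j+1})$. Let $k_{j+1}=k_j+1$ if $p_j\neq\xi_j$, and $k_{j+1}=k_j$ otherwise.
\end{enumerate}
Thus the stake is halved whenever the estimated outcome $p_j$ differs from the forecast $\xi_j$.

Define a strategy as follows. On a string $\rho$, simulate the procedure, answering a query at $i$ by $\rho(\pi(i))$ and diverging if $\pi(i)\geq|\rho|$. If a round with $v_j=|\rho|$ is reached, output $a_j$. By (a), on input $J(x_g)\res v$ this strategy stakes $a_j$ if $v=v_j$, and $0$ if $v$ is not one of the $v_j$. So by \eqref{eq:bound}, the products $\prod_{i<j}(1+a_i\zeta^g_{v_i})$ are bounded by a constant independent of $g$ and $j$.

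Now put
\[
L_j(g)=\prod_{i<j}(1+a_i\xi_i).
\]
The numbers $v_j$, $k_j$, $m_{j+1}$ and $\xi_j$ depend only on $g\res m_j$, whereas the sign of $a_j$ is given by the next bit of $g$. So $(L_j)$ is a nonnegative martingale of mean $1$. Let $L_\infty$ be its almost sure limit.

Let $N(g)$ be the number of $i$ with $p_i\neq\zeta^g_{v_i}$. By (c), $\lambda(N>j)\leq\sum_{i\geq j}8^{-i}$, and so $3^N$ is integrable. For every $i$,
\[
\frac{1+a_i\xi_i}{1+a_i\zeta^g_{v_i}}\leq\frac{1+2^{-k_i}}{1-2^{-k_i}}\leq3 .
\]
The ratio on the left is $1$ unless $p_i\neq\zeta^g_{v_i}$ or $p_i\neq\xi_i$. By (d), the second alternative occurs at most once for each value of $k_i$. Since $\prod_{k\geq1}(1+2^{-k})/(1-2^{-k})$ converges, there is a constant $c$ with $L_j\leq c\,3^N$ for all $j$. By dominated convergence, $\Ex L_\infty=1$.

So $L_\infty>0$ on a set of positive measure. There $L_{j+1}/L_j\to1$, which means $a_j\to0$. Therefore
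\begin{equation}\label{eq:often}
p_j\neq\xi_j\ \text{for infinitely many $j$, on a set of positive measure.}
\end{equation}

Suppose some countable set contains $\zeta^g$ for almost every $g$. By the Lebesgue density theorem, almost every $g$ is a point of density $1$ of $\{h\mid\zeta^h=\zeta^g\}$. For such $g$ and all large $j$, this set fills more than $3/4$ of the cylinder above $g\res m_j$. Then by (c) the function $p$ takes the value $\zeta^g_{v_j}$ more than half of the time, so $\xi_j=\zeta^g_{v_j}$. Since $N$ is almost surely finite, also $p_j=\zeta^g_{v_j}$ for all large $j$. This contradicts \eqref{eq:often}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Lemma \ref{lem:zero} it remains to refute $\alpha>0$. Fix $r$ as in Lemma \ref{lem:good}. For each functional $\Psi$ and each $C\in\omega$, consider the set of $x$ for which there is an $r$-good pair $(x,z)$ with $\zeta(x,z)=\Psi(J(x))$ and with constant $C$ in Definition \ref{df:good}(3). These are countably many Borel sets with cofinal union. By Proposition \ref{pro:martin}(2), one of them contains a pointed family $(x_g)$ over some $t$. The hypotheses of Lemma \ref{lem:gambler} hold for $\zeta^g=\Psi(J(x_g))$.

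For almost every $g$, stability gives $f(x_g)\equiv_T f(t)$, and the conclusion of Lemma \ref{lem:K} holds with $\sigma_n=z\res\ell(n)$ for each of the countably many $z\equiv_T f(t)$. Fix such a $g$, and take $z$ such that $(x_g,z)$ is $r$-good and $\zeta(x_g,z)=\zeta^g$. Then $z\equiv_T f(t)$. By Definition \ref{df:good}(2), for all large $n$ and all $v<n$, the numbers $K_v^{x_g}(z\res\ell(n))$ and $K_v^t(z\res\ell(n))$ lie on the same side of $\theta_n$. So for all large $v$, the value $\zeta_v(t,z)$ is defined and equals $\zeta^g_v$.

Thus $\zeta^g$ is determined by $z\in\deg f(t)$ up to finitely many terms. A single countable set therefore contains $\zeta^g$ for almost every $g$, contradicting Lemma \ref{lem:gambler}.
\end{proof}

\end{document}
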